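\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}{Definition}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\dn}{{\cal D}_n}
\newcommand{\F}{{\cal F}}
\newcommand{\Hf}{{\cal H}^{\varphi}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{The Exact Size of the Trace of a Continuous Semimartingale
is Determined by its Quadratic Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an area formula for an arbitrary continuous semimartingale $X$ in
$\R^d$. Almost surely, for every Borel set of times $E$, the Hausdorff measure
of $X(E)$ in the gauge $r^2\log\log(1/r)$ equals the integral over $E$ of an
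explicit concave function of the quadratic variation matrix. No Markov property,
ellipticity or regularity of coefficients is assumed.

We also show that the trace is capacity-equivalent to the unit square if and only
if the quadratic variation has rank at least three on a set of positive measure,
and that rank two suffices for Hausdorff dimension two. Thus the theorems of
Ciesielski--Taylor and of Pemantle--Peres--Shapiro on spatial Brownian motion
extend to all continuous semimartingales, although the Green function estimates
behind them do not.
\end{abstract}

\noindent{\bf Keywords:} semimartingale, Hausdorff measure, capacity, occupation
measure, quadratic variation.

\section{Introduction and main results}

For $d\ge3$, the size of the Brownian trace in $\R^d$ is known exactly, in two
senses. L\'evy \cite{Levy} and Ciesielski and Taylor \cite{CT} showed that it has
positive and finite Hausdorff measure in the gauge
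\[
\varphi(r)=r^2\log\log(1/r).
\]
Pemantle, Peres and Shapiro \cite{PPS} showed that its capacity is comparable to
that of the unit square, uniformly over all decreasing kernels. Exact results of
these kinds have since been obtained for other processes, including L\'evy
processes \cite{Rosen}, Gaussian fields \cite{Tal} and super-Brownian motion
\cite{Del}. The proofs use independence, a Markov property with Green function
bounds, or Gaussian structure.

A general stochastic integral has none of these, and the usual estimates can fail
even under uniform ellipticity. For example, if the diffusion matrix is
$I+\kappa xx^T/|x|^2$ with $\kappa>d-2$, the distance to the origin is a multiple
of a Bessel process of dimension $\delta=1+(d-1)/(1+\kappa)<2$. This martingale
returns to the origin, and its expected time within distance $r$ of it has order
$r^\delta\gg r^2$. With adapted coefficients, it can be steered in this way
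towards points of its own past. For uniformly elliptic martingales on the
lattice, Menshikov and Popov \cite{MP} obtained a lower bound $n^{1/2+c}$ on the
range after $n$ steps. They noted that they had no example with a smaller range
than simple random walk.

Here we show that both Brownian theorems have exact counterparts for every
continuous semimartingale. We know of no earlier determination of even the
Hausdorff dimension of the trace in this generality.

Let $X$ be a continuous semimartingale in $\R^d$, $d\ge2$. Write its matrix of
quadratic covariations as
\[
d\langle X\rangle_t=a_t\,d\Gamma_t ,
\]
where $\Gamma$ is continuous and increasing, for instance
$\Gamma=\tr\langle X\rangle$. For a nonnegative definite matrix $a$, define
\begin{equation}\label{eq:h}
h(a)=\inf\Big\{\frac12\int_{\R^d}\nabla u\cdot a\nabla u\;:\;
u\in C_c^\infty(\R^d),\ U\text{ open},\ \diam U\le1,\ \int_Uu^2=1\Big\}.
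\end{equation}
This function is concave and homogeneous of degree one, so the measure
$h(a_t)\,d\Gamma_t$ does not depend on the choice of $\Gamma$. It is positive
exactly when $\rank a\ge3$ (Lemma~\ref{lem:h}). Let $\Hf$ denote Hausdorff measure,
defined using the sums $\sum\varphi(\diam F_i)$ over arbitrary covers. We set
$\varphi(r)=r^2$ for $r\ge e^{-e}$.

\begin{thm}[An area formula]\label{thm:area}
With probability one,
\[
\Hf(X(E))=\int_E h(a_t)\,d\Gamma_t
\qquad\text{for all Borel sets }E\subset[0,\infty).
\]
\end{thm}

Since the right-hand side is additive, the images of disjoint sets of times
overlap in an $\Hf$-null set. In this sense no adapted strategy can make a
semimartingale retrace its path.

The {\bf capacity} of a compact set $\Lambda$ in a weakly decreasing kernel
$f:[0,\infty)\to[0,\infty]$ is given by
\[
\Cp_f(\Lambda)^{-1}=\inf_\nu{\cal E}_f(\nu),\qquad
{\cal E}_f(\nu)=\iint f(|x-y|)\,d\nu(x)\,d\nu(y),
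\]
where $\nu$ ranges over probability measures on $\Lambda$.

\begin{dfn}[\cite{PP,PPS}]
Two compact sets $\Lambda,\Lambda'$ are {\bf capacity-equivalent} if, for some
$C<\infty$, we have $C^{-1}\Cp_f(\Lambda')\le\Cp_f(\Lambda)\le C\Cp_f(\Lambda')$
for every such $f$.
\end{dfn}

\begin{thm}\label{thm:cap}
With probability one, for every compact $E\subset[0,\infty)$ the following are
equivalent:
\begin{enumerate}
\item[(a)] $X(E)$ is capacity-equivalent to $[0,1]^2$;
\item[(b)] $\Hf(X(E))>0$;
\item[(c)] $\rank a_t\ge3$ on a subset of $E$ of positive $d\Gamma$-measure.
\end{enumerate}
\end{thm}

For dimension, one direction fewer is enough. Linear Brownian motion shows that
the rank cannot be lowered further.

\begin{thm}\label{thm:dim}
With probability one, $X(E)$ has Hausdorff dimension $2$ for every Borel set $E$
such that $\rank a_t\ge2$ on a subset of $E$ of positive $d\Gamma$-measure.
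\end{thm}

These theorems apply, for example, to solutions of It\^o equations with
measurable, degenerate or path-dependent coefficients, and to processes with
singular drift of finite variation, such as reflected semimartingales.

\subsection{The occupation measure}

All three statements are invariant under continuous, strictly increasing changes
of time. Take as a new clock the sum of $t$, $\tr\langle X\rangle_t$ and the total
variation of the drift. After a translation, we may then assume that
\begin{equation}\label{eq:norm}
X_t=M_t+\int_0^tb_s\,ds,\qquad d\langle M\rangle_t=a_t\,dt,\qquad
\tr a_t\le1,\quad|b_t|\le1,
\end{equation}
where $M$ is a continuous martingale with $M_0=0$ in a filtration $(\F_t)$.
{\bf We assume (\ref{eq:norm}) from now on.} We work on the time interval
$[0,1]$, as the proofs are the same on any bounded interval, and we put $a_t=0$
and $b_t=0$ outside it.

Let $\mu$ be the {\bf occupation measure} of $X$, and define a matrix-valued
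density $\alpha$ by
\[
\mu(\Lambda)=\int_0^1\one_\Lambda(X_t)\,dt,\qquad
\int_\Lambda\alpha\,d\mu=\int_0^1\one_\Lambda(X_t)\,a_t\,dt .
\]
Write $\dn$ for the collection of half-open dyadic cubes of side $2^{-n}$, and
$B(x,r)$ for the closed ball. All our lower bounds follow from the next theorem.

\begin{thm}\label{thm:occ}
With probability one:
\begin{enumerate}
\item[(i)] Up to a $\mu$-null set, $\{x:\rank\alpha(x)\ge3\}$ is covered by
countably many Borel sets $G$, each satisfying
\[
\sup_{n\ge0}\ 4^n\sum_{Q\in\dn}\mu(G\cap Q)^2<\infty .
\]
\item[(ii)] For $\mu$-a.e.\ $x$ with $\rank\alpha(x)\ge3$,
\[
\limsup_{\diam F\downarrow0}\ \frac{\mu(F)}{\varphi(\diam F)}
\le\frac1{h(\alpha(x))},
\]
where $F$ ranges over closed sets containing $x$.
\item[(iii)] For $\mu$-a.e.\ $x$ with $\rank\alpha(x)\ge2$, we have
$\mu(B(x,r))\le r^{2-o(1)}$ as $r\downarrow0$.
\end{enumerate}
\end{thm}

The idea of the proof is to freeze the coefficients in space. By the
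differentiation theorem for $\mu$, the covariance averaged over {\em all} visits
is nearly the constant $\alpha(x)$ throughout a small ball about a typical point
$x$. This matrix is not adapted, but countably many test functions serve all of
its possible values. It\^o's formula then bounds the mass of a ball by a small
multiple of the mass of a larger ball, plus a term with an exponential tail.
Iterating this inequality replaces the Green function bound. Freezing the density
of a matrix-valued measure that satisfies a linear differential equation is a
familiar device in geometric measure theory; see De Philippis and Rindler
\cite{DR}. For Brownian motion, variational constants like (\ref{eq:h}) appear in
the study of thick points \cite{DPRZ}.

The upper bound in Theorem~\ref{thm:area} follows the classical plan of covering
the trace by sets in which the path stays unusually long. Such stays are rare
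events, and a controller could prevent any one of them. We show that this forces
$a_t$ to oscillate at the corresponding scale. A bounded function can do so at
only a few scales near a typical time.

Section~\ref{sec:ubcap} bounds capacities from above, and Section~\ref{sec:lb}
deduces the lower bounds from Theorem~\ref{thm:occ}. Section~\ref{sec:ubH}
completes the area formula, and Section~\ref{sec:occ} proves
Theorem~\ref{thm:occ}. Throughout, $W$ is a standard Brownian motion in $\R^d$ and
$B_K$ is the open ball of radius $K$ about $0$. We write $|E|$ for the Lebesgue
measure of a set of times, and $|a|$ for the Hilbert--Schmidt norm of a matrix.

\section{Upper bounds on capacities}\label{sec:ubcap}

Let $N_n(\Lambda)$ be the number of cubes of $\dn$ that meet $\Lambda$. The
following criterion is the one used in \cite[Section~2]{PPS}.

\begin{lem}\label{lem:crit}
Let $\Lambda\subset\R^d$ be compact.
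\begin{enumerate}
\item[(a)] If $\sup_n4^{-n}N_n(\Lambda)<\infty$, then
$\Cp_f(\Lambda)\le C\Cp_f([0,1]^2)$ for all $f$.
\item[(b)] If $\Lambda$ carries a probability measure $\nu$ with
$\sup_n4^n\sum_{Q\in\dn}\nu(Q)^2<\infty$, then
$\Cp_f(\Lambda)\ge c\Cp_f([0,1]^2)$ for all $f$, where $c>0$.
\item[(c)] The conclusion of (b) implies $\inf_n4^{-n}N_n(\Lambda)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F_\nu(r)=(\nu\times\nu)\{|x-y|\le r\}$. Integrating over the level sets of
$f$ shows that if $F_\nu\le CF_{\nu'}$ on $(0,\infty)$, then
${\cal E}_f(\nu)\le C{\cal E}_f(\nu')$ for all $f$. For $2^{-n-1}<r\le2^{-n}$, the
quantity $F_\nu(r)$ is comparable to $\sum_{Q\in\dn}\nu(Q)^2$. By Cauchy--Schwarz,
this sum is at least $1/N_n(\Lambda)$ when $\nu(\Lambda)=1$.

Hence $F_\nu(r)\ge c\min(r^2,1)$ for every probability measure on the square or on
a set as in (a). Also $F_\nu(r)\le C\min(r^2,1)$ for Lebesgue measure on the square
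and for a measure as in (b). This gives (a) and (b). For (c), take
$f=\one_{[0,2^{-n}]}$.
\end{proof}

\begin{prop}\label{prop:count}
With probability one, $\sup_n4^{-n}N_n(X[0,1])<\infty$. Moreover,
$N_n(X(E))=o(4^n)$ for every compact $E\subset[0,1]$ on which $\rank a_t\le2$
almost everywhere.
\end{prop}

\begin{proof}
Enlarging the probability space, write $dM=\sigma_t\,dW$ with
$\sigma_t=\sqrt{a_t}$. For an integer $T\ge1$ and a matrix $\sigma$ with
$|\sigma|\le1$, let $v_T(\sigma)$ be the expected volume of the closed
$(1+\sqrt d)$-neighborhood of $\sigma W[0,T]$. This is upper semicontinuous in
$\sigma$ and at most $CT$. If $\rank\sigma\le2$, then $\sigma W$ is a Lipschitz
image of planar Brownian motion, whose trace has zero area, and so
$v_T(\sigma)=o(T)$ by scaling.

Fix $T$, and let $\rho=T4^{-n}$ and $I_j=[j\rho,(j+1)\rho]$. Let $\bar\sigma_j$ be
the average of $\sigma_t$ over $I_{j-1}$, and put
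\[
\xi_j=N_n(X(I_j)),\qquad e_j=\rho^{-1}\int_{I_j}|\sigma_t-\bar\sigma_j|^2\,dt\le4 .
\]
By the Burkholder inequalities, $\E[\xi_j^2\mid\F_{j\rho}]\le C_T$. Compare $X$ on
$I_j$ with $X_{j\rho}+\bar\sigma_j(W_t-W_{j\rho})$. For large $n$, Doob's
inequality bounds the conditional probability that they ever differ by more than
$2^{-n}$ by $4T\,\E[e_j\mid\F_{j\rho}]$. Therefore
\[
\E[\xi_j\mid\F_{j\rho}]\le v_T(\bar\sigma_j)+C_T\,\E[e_j\mid\F_{j\rho}]^{1/2}
\le v_T(\bar\sigma_j)+1+C_T'\,\E[e_j\mid\F_{j\rho}] .
\]

Sum the variables $\xi_j-C_T'e_j$ over the blocks that meet a fixed dyadic
interval $J$. The result differs from the sum of their conditional means by a
variable of mean zero and variance $O(4^n)$. By Borel--Cantelli this difference is
a.s.\ $o(4^n)$. The step function equal to $\bar\sigma_j$ on $I_j$ converges
boundedly and almost everywhere to $\sigma_t$, so $\rho\sum_je_j\to0$. Thus a.s.,
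for all $T$ and $J$,
\[
\limsup_n4^{-n}N_n(X(J))\le\int_J\frac{v_T(\sigma_t)+1}T\,dt .
\]
Taking $J=[0,1]$ gives the first assertion. The inequality extends to all compact
sets in place of $J$, by covering them with finitely many dyadic intervals.
Letting $T\to\infty$ gives the second assertion.
\end{proof}

\section{Lower bounds on capacities and Hausdorff measure}\label{sec:lb}

In this section we assume Theorem~\ref{thm:occ}. First we relate $\alpha$ to
$a_t$.

\begin{lem}\label{lem:h}
\begin{enumerate}
\item[(a)] $h(a)>0$ if and only if $\rank a\ge3$.
\item[(b)] $\rank\alpha(X_t)\ge\rank a_t$ for a.e.\ $t\in[0,1]$.
\item[(c)] $\int_0^1\one_\Lambda(X_t)h(a_t)\,dt\le\int_\Lambda h(\alpha)\,d\mu$
for all Borel sets $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In $\R^3$, Hardy's inequality gives $\int_Uu^2\le4\int|\nabla u|^2$ whenever
$\diam U\le1$. Apply it on each affine subspace parallel to the top three
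eigenvectors of $a$. This shows that $8h(a)$ is at least the third largest
eigenvalue.

If the range of $a$ lies in a plane, use orthogonal coordinates $(y,z)$ with $y$
in that plane. Let $U$ be a small ball about $0$, and take $u=u_0(y)\chi(z)$, where
$\chi$ is a fixed bump function and $u_0=1$ on the unit disc. The planar Dirichlet
integral of $u_0$ can be made arbitrarily small, so $h(a)=0$.

(b) Let $\Pi(x)$ be the orthogonal projection onto $\ker\alpha(x)$. Then
$\int_0^1\tr(\Pi(X_t)a_t)\,dt=\int\tr(\Pi\alpha)\,d\mu=0$. Hence
$\ker\alpha(X_t)\subset\ker a_t$ for a.e.\ $t$.

(c) By (\ref{eq:h}) and separability, $h(a)=\inf_i\tr(S_ia)$ for a sequence of
matrices $S_i$. As a function of $\Lambda$, the left-hand side of (c) is a measure
whose density with respect to $\mu$ is at most $\tr(S_i\alpha)$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}, lower bound]
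By inner regularity we may take $E$ compact. For $\delta>0$ and $i\ge1$, let
\[
\Lambda_i=\{x\in X(E):i\delta<h(\alpha(x))\le(i+1)\delta\}.
\]
By Theorem~\ref{thm:occ}(ii), for $\mu$-a.e.\ $x\in\Lambda_i$, all sufficiently
small closed sets $F\ni x$ satisfy $\varphi(\diam F)\ge i\delta\,\mu(F)$. The mass
distribution principle, in the local form of Rogers and Taylor \cite{RT}, gives
$\Hf(\Lambda_i)\ge i\delta\,\mu(\Lambda_i)$. Sum over $i$, let $\delta\downarrow0$,
and use Lemma~\ref{lem:h}(c):
\[
\Hf(X(E))\ge\int_{X(E)}h(\alpha)\,d\mu\ge\int_Eh(a_t)\,dt .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Suppose (c) holds. By Lemma~\ref{lem:h}(b), one of the sets $G$ in
Theorem~\ref{thm:occ}(i) has $\mu(G\cap X(E))>0$. The normalized restriction of
$\mu$ to $G\cap X(E)$ satisfies the hypothesis of Lemma~\ref{lem:crit}(b).
Proposition~\ref{prop:count} supplies the hypothesis of Lemma~\ref{lem:crit}(a).
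So (a) holds.

If (c) fails, then (a) fails by Proposition~\ref{prop:count} and
Lemma~\ref{lem:crit}(c). The equivalence of (b) and (c) follows from
Lemma~\ref{lem:h}(a) and Theorem~\ref{thm:area}, whose proof is completed in the
next section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
The upper bound follows from Proposition~\ref{prop:count}. For the lower bound we
may take $E$ compact. By Lemma~\ref{lem:h}(b), the estimate in
Theorem~\ref{thm:occ}(iii) holds on a subset of $X(E)$ of positive $\mu$-measure,
so the mass distribution principle applies.
\end{proof}

\section{The upper bound on Hausdorff measure}\label{sec:ubH}

\subsection{Long stays}

Call a pair $(U,\theta)$ {\bf admissible} if $U\subset\R^d$ is a bounded open set
containing $0$, and $\frac12\int|\nabla u|^2<\theta\int_Uu^2$ for some
$u\in C_c^\infty(\R^d)$. We begin with a standard estimate for Brownian motion.

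\begin{lem}\label{lem:gauss}
If $(U,\theta)$ is admissible, there are $\theta'\in(0,\theta)$ and $c,\eta>0$ such
that
\[
\P\Big[\int_0^T\one_U(W_s)\,ds\ge\lambda\Big]\ge ce^{-\theta'\lambda}-e^{-\eta T}
\qquad\text{for all }\lambda,T>0 .
\]
\end{lem}

\begin{proof}
Choose $\theta'<\theta$ and $V\in C_c^\infty(U)$ with $0\le V\le1$ and
$\frac12\int|\nabla u|^2<\theta'\int Vu^2$. On a large ball, the top Dirichlet
eigenvalue $\eta$ of $\frac12\Delta+\theta'V$ is then positive. Let $\psi$ be its
positive eigenfunction, with maximum $1$. Let $\tau$ be the time when
$\int_0^tV(W_s)\,ds$ reaches $\lambda$. Stop the martingale
\[
\psi(W_t)\exp\Big(\theta'\int_0^tV(W_s)\,ds-\eta t\Big)
\]
at $\tau\wedge T$, or on leaving the ball if that is earlier. This gives
$\psi(0)\le e^{\theta'\lambda}(\P[\tau\le T]+e^{-\eta T})$.
\end{proof}

The next lemma transfers such estimates to semimartingales. It combines
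Lindeberg's comparison method with a perturbed test function, as in \cite{Kush}.
Its additive error is exponentially small, so it applies to rare events.

\begin{lem}\label{lem:compare}
Let $T\ge T_0(d)$ and $\epsilon=T^{-14}$. Let $(Y_u)_{0\le u\le T}$ be a process of
the form (\ref{eq:norm}) whose drift satisfies $|b_u|\le\epsilon$. Let $\bar a$ be
nonnegative definite with $\tr\bar a\le1$, and put $R_u=\int_0^u(a_v-\bar a)\,dv$.
Let $V:\R^d\to[0,1]$ be smooth, with $|\nabla^jV|\le T^j$ for $j\le4$. Then for
every $\lambda$,
\[
\P\Big[\int_0^TV(Y_u)\,du\ge\lambda-1\ \text{ or }\
\sup_{u\le T}|R_u|\ge\epsilon\Big]
\ \ge\ \frac14\,\P\Big[\int_0^TV(\sqrt{\bar a}\,W_u)\,du\ge\lambda\Big]-e^{-T}.
\]
\end{lem}

\begin{proof}
Let $\Phi(\ell)=(1+e^{T(\lambda-\ell)})^{-1}$, so that $|\Phi^{(j)}|\le CT^j\Phi$
for $j\le4$. Define
\[
w(u,y,\ell)=\E\,\Phi\Big(\ell+\int_0^{T-u}V(y+\sqrt{\bar a}\,W_v)\,dv\Big),
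\qquad w_2=\tfrac12\nabla_y^2w .
\]
The $j$-th derivatives of the inner integral in $y$ are at most $T^{j+1}$.
Differentiating under the expectation gives
\begin{equation}\label{eq:wder}
|\nabla_y^jw|\le CT^{3j}w\quad(j\le4),\qquad
|\partial_uw_2|+|\partial_\ell w_2|\le CT^7w .
\end{equation}
By the Markov property of $W$,
\[
\partial_uw+V(y)\,\partial_\ell w+\tr(\bar aw_2)=0 .
\]

Evaluate these functions at $(u,Y_u,\ell_u)$, where $\ell_u=\int_0^uV(Y_v)\,dv$,
and set
\[
\Xi_u=w-\tr(w_2R_u),\qquad \tau=T\wedge\inf\{u:|R_u|\ge\epsilon\}.
\]
By It\^o's formula, the drift of $w$ is $\tr(w_2(a_u-\bar a))+b_u\cdot\nabla_yw$.
The first term cancels in $\Xi$, because $dR_u=(a_u-\bar a)\,du$. By
(\ref{eq:wder}), the drift of $w_2$ has norm at most $CT^{12}w$. So up to time
$\tau$ we have $|\Xi-w|\le CT^{-8}w$, and the drift of $\Xi$ is at least
$-CT^{-2}\Xi$. Hence $e^{Cu/T^2}\Xi_u$, stopped at $\tau$, is a bounded positive
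submartingale. For large $T$ it follows that
\[
\E\,w(\tau,Y_\tau,\ell_\tau)\ge\tfrac12w(0,0,0)
\ge\tfrac14\,\P\Big[\int_0^TV(\sqrt{\bar a}\,W_u)\,du\ge\lambda\Big].
\]
Now $w\le1$ always. Off the event in the statement we have $\tau=T$, and
$w(\tau,Y_\tau,\ell_\tau)=\Phi(\ell_T)\le e^{-T}$.
\end{proof}

The same proof works conditionally on the initial $\sigma$-field, when $\bar a$
and $V$ are measurable with respect to it.

\subsection{Most times are thick}

For large $n$ and $t\in[0,1]$, put
\[
r_n=\frac1{n!},\quad T_n=(\log n)^2,\quad\rho_n=T_nr_n^2,\quad
s_n=t+2\rho_{n+1},\quad\bar a_n=\frac1{\rho_n}\int_{s_n-\rho_n}^{s_n}a_v\,dv .
\]
Let $I_n(t)=[s_n,s_n+\rho_n]$. Then $I_{n+1}(t)$ ends before $I_n(t)$ begins,
$\bar a_n$ is $\F_{s_n}$-measurable, and $\varphi(r_n)\sim r_n^2\log n$.

Each coordinate of $M$ is a Brownian motion run with a Lipschitz clock. So by
L\'evy's modulus of continuity, a.s.
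\begin{equation}\label{eq:mod}
\sup_{|s-t|\le\delta}|X_s-X_t|=O\big(\sqrt{\delta\log(1/\delta)}\big),
\qquad\text{and hence}\qquad\sup_t|X_{s_n}-X_t|=o(r_n).
\end{equation}

Fix an admissible pair $(U,\theta)$ and a large constant $c_d$. Call $t$
{\bf $n$-thick} if, during $I_n(t)$, the path spends time at least
$\theta^{-1}r_n^2\log n$ within distance $c_dr_n/T_n$ of the set
$X_{s_n}+r_n\sqrt{\bar a_n}\,U$. Let $\Theta_L$ be the set of $t\in[0,1]$ that are
$n$-thick for some $n\in[L,2L]$.

\begin{prop}\label{prop:thick}
There is $\delta>0$ such that $\E\,\big|[0,1]\setminus\Theta_L\big|\le L^{-\delta}$
for all large integers $L$.
\end{prop}

\begin{proof}
For $s\in\R$ and $0\le u\le\rho_n$, let
\[
R_n(s,u)=\int_s^{s+u}a_v\,dv-\frac u{\rho_n}\int_{s-\rho_n}^sa_v\,dv .
\]
Call $t$ {\bf $n$-irregular} if $\sup_u|R_n(s_n,u)|\ge T_n^{-14}r_n^2$.

We first show that irregular scales are few. The function $R_n(\cdot,u)$ is the
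convolution of $a$ with a step function of integral zero. The Fourier transform of
this step function is at most $C\min(\rho_n^2|\xi|,1/|\xi|)$ in modulus. The
sequence $\rho_n$ is lacunary, so $\sum_n\min(\rho_n|\xi|,1/(\rho_n|\xi|))^2$ is
bounded uniformly in $\xi$. Plancherel's theorem gives
\[
\sum_n\rho_n^{-3}\int_{\R}\int_0^{\rho_n}|R_n(s,u)|^2\,du\,ds
\le C\int|a_v|^2\,dv\le C .
\]
Also $R_n(s,\cdot)$ is $2$-Lipschitz and vanishes at $0$. So if $t$ is
$n$-irregular, the inner integral at $s=s_n$ is at least $c(T_n^{-15}\rho_n)^3$.
Consequently, for every sample path,
\begin{equation}\label{eq:few}
\int_0^1\#\{n\in[L,2L]:t\text{ is $n$-irregular}\}\,dt\le C(\log L)^{90}.
\end{equation}

Next fix $t$. Apply Lemma~\ref{lem:compare}, conditionally on $\F_{s_n}$, with
\[
Y_u=\frac{X_{s_n+r_n^2u}-X_{s_n}}{r_n},\qquad T=T_n,\qquad\bar a=\bar a_n,\qquad
\lambda=1+\theta^{-1}\log n .
\]
The drift of $Y$ is at most $r_n\le T_n^{-14}$. For $V$ take a mollified indicator
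that equals $1$ on $\sqrt{\bar a_n}\,U$ and vanishes outside its
$c_d/T_n$-neighborhood. This satisfies the derivative bounds if $c_d$ is large
enough. Together with Lemma~\ref{lem:gauss}, we obtain for large $n$
\[
\P[\,t\text{ is $n$-thick or $n$-irregular}\mid\F_{s_n}]\ge cn^{-\gamma},
\qquad\gamma=\theta'/\theta<1 .
\]

This event belongs to $\F_{s_{n-1}}$. Let $S(t)$ count the $n\in[L,2L]$ for which
it occurs. Successive conditioning gives $\E e^{-S(t)}\le\exp(-2c'L^{1-\gamma})$
for some $c'>0$, and so
\[
\P[S(t)\le c'L^{1-\gamma}]\le\exp(-c'L^{1-\gamma}).
\]
If $t\notin\Theta_L$, then $S(t)$ counts only irregular scales. By (\ref{eq:few})
and Markov's inequality,
\[
\E\,\big|[0,1]\setminus\Theta_L\big|
\le\exp(-c'L^{1-\gamma})+CL^{\gamma-1}(\log L)^{90}.\qedhere
\]
\end{proof}

\subsection{Covering the trace}

We must first show that exceptional times contribute nothing.

\begin{lem}\label{lem:null}
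With probability one, $\Hf(X(J))\le C|J|$ for all intervals $J\subset[0,1]$.
Consequently $\Hf(X(E))=0$ whenever $|E|=0$.
\end{lem}

\begin{proof}
Use an admissible pair with $U=B_1$. Put $j=L^2$, and divide $[0,1]$ into intervals
$I$ of length $4^{-j}$. By (\ref{eq:mod}), for large $L$ all of these have
$\diam X(I)\le r_{2L}$.

For each $t\in\Theta_L$ within distance $4^{-j}$ of $J$, choose $n\in[L,2L]$ such
that $t$ is $n$-thick, and take the ball $B(X_t,2r_n)$. These balls cover $X(I)$
for every $I$ that meets both $J$ and $\Theta_L$. By (\ref{eq:mod}), the path
spends time at least $c\varphi(r_n)$ in such a ball during $[t,t+2\rho_L]$. Select
a disjoint subfamily whose fivefold enlargements cover all the balls. The sum of
$\varphi(\diam)$ over these enlargements is at most $C(|J|+o(1))$ as
$L\to\infty$.

Let $\Sigma_L$ be the sum of $\varphi(\diam X(I))$ over the intervals $I$ that miss
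$\Theta_L$. By Proposition~\ref{prop:thick}, their expected number is at most
$4^jL^{-\delta}$. For all $r$ we have $\varphi(r)\le C(4^{-j}+r^2)\log j$, and
$\E(\diam X(I))^4\le C16^{-j}$. So by Cauchy--Schwarz,
\[
\E\Sigma_L\le(4^jL^{-\delta})^{1/2}\big(C4^{-j}\log^2j\big)^{1/2}
\le CL^{-\delta/2}\log L .
\]
Thus $\liminf_L\Sigma_L=0$ a.s., which proves the lemma.
\end{proof}

The next lemma is the usual Vitali argument, with no loss in the constant.

\begin{lem}\label{lem:vitali}
Let $\nu$ be a finite measure on $\R^d$. Suppose each point of $\Lambda$ lies in
closed sets $F$ of arbitrarily small positive diameter with
$\varphi(\diam F)\le\theta\nu(F)$. Then $\Hf(\Lambda)\le\theta\nu(\R^d)$.
\end{lem}

\begin{proof}
Consider such sets of diameter less than $\delta$. Select disjoint ones
$F_1,F_2,\ldots$ greedily, so that every set $F$ of the family meets some $F_i$
with $\diam F_i\ge\frac12\diam F$. Then
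$\sum\varphi(\diam F_i)\le\theta\nu(\R^d)$. A point of $\Lambda$ outside the closed
set $F_1\cup\dots\cup F_m$ lies within $2\diam F_i$ of some $F_i$ with $i>m$. So
$\Lambda$ has a cover of mesh $5\delta$ and cost at most
\[
\sum_{i\le m}\varphi(\diam F_i)+25\sum_{i>m}\varphi(\diam F_i).
\]
Let $m\to\infty$, and then $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}, upper bound]
Consider the countably many admissible pairs $(U,\theta)$ in which $\theta$ is
rational and $U$ is a finite union of rational balls. Let $E_0$ be the set of
Lebesgue points $t\in(0,1)$ of $a$ that are $n$-thick infinitely often for each of
these pairs. By Proposition~\ref{prop:thick} and Borel--Cantelli along $L=2^i$, we
have $|E_0|=1$ a.s.

Let $t\in E_0$ and let $\theta_1>h(a_t)$ be rational. By (\ref{eq:h}), there are a
function $u$, an open set $U'$ of diameter at most $1$, and a matrix
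$a'=a_t+\delta I$ with $\delta>0$, such that
$\frac12\int\nabla u\cdot a'\nabla u<\theta_1\int_{U'}u^2$. Change variables by
$\sqrt{a'}$, and then translate and slightly shrink the set $(a')^{-1/2}U'$. This
produces a pair $(U,\theta_1)$ in our countable family with
$\diam(\sqrt{a_t}\,U)\le1$.

Since $t$ is a Lebesgue point, $\bar a_n\to a_t$. By (\ref{eq:mod}), for infinitely
many $n$ there is therefore a closed set $F\ni X_t$ such that
\[
0<\diam F\le(1+o(1))r_n,\qquad
|\{s\in I_n(t):X_s\in F\}|\ge\theta_1^{-1}r_n^2\log n .
\]

Now let $E\subset E_0\cap\{t:h(a_t)<\theta\}$ be measurable, and let
$O\subset(0,1)$ be an open set containing $E$. For each $t\in E$ we can take
$\theta_1<\theta$ above. So Lemma~\ref{lem:vitali} applies to $X(E)$, with $\nu$
the image under $X$ of Lebesgue measure on $O$. It gives $\Hf(X(E))\le\theta|O|$,
and hence $\Hf(X(E))\le\theta|E|$.

For a general Borel set $E$, split $E\cap E_0$ into pieces on which $h(a_t)$ varies
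by less than $\epsilon$. Apply Lemma~\ref{lem:null} to $E\setminus E_0$. We get
$\Hf(X(E))\le\int_Eh(a_t)\,dt+\epsilon$ for every $\epsilon>0$.
\end{proof}

\section{Proof of the occupation estimates (Theorem~\ref{thm:occ})}\label{sec:occ}

\subsection{Test functions}

For a nonnegative definite matrix $a$ and a smooth function $g$, define
\[
H_ag=\tfrac12\tr(a\nabla^2g)+\tfrac12\nabla g\cdot a\nabla g .
\]
This expression is linear in $a$. Fix a countable set
${\cal G}\subset C_c^\infty(\R^d)$ that contains a $C^2$-dense subset of
$C_c^\infty(B_K)$ for every integer $K$.

\begin{lem}\label{lem:test}
Let $\rank a=k$, and let $U\subset\R^d$ be a bounded Borel set. Consider the
inequality
\begin{equation}\label{eq:test}
H_ag\le\theta\big(-\one_U+CK^{-k}\one_{B_K}\big),\qquad
g\in{\cal G}\cap C_c^\infty(B_K).
\end{equation}
\begin{enumerate}
\item[(a)] If $k\ge3$, $\theta>0$ and $\theta(\diam U)^2<h(a)$, there is $C\ge1$
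such that (\ref{eq:test}) has a solution for every large integer $K$.
\item[(b)] If $k=2$, there is $C\ge1$ such that for every large integer $K$,
(\ref{eq:test}) has a solution with some $\theta=\theta(K)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to find $g\in C_c^\infty(B_K)$, since a close enough element of
${\cal G}$ then works with $C+1$. Use orthogonal coordinates $(y,z)$, with
$y\in\R^k$ in the range of $a$ and $z$ in its kernel. The operator
${\cal L}=\frac12\tr(a\nabla^2)$ acts only on $y$, and is elliptic in $y$. Let
$U_0$ be the projection of $U$ onto $\R^k$. In either variable, let $\chi$ be a
smooth cutoff with values in $[0,1]$, equal to $1$ within distance $1/4$ of the
origin and to $0$ beyond distance $1/2$. Since $\chi^2\le\chi$,
\begin{equation}\label{eq:cyl}
H_a\big(\chi(z/K)g_1(y)\big)\le\chi(z/K)\,H_ag_1(y).
\end{equation}

(a) Choose $D>\diam U$ with $\kappa=\theta D^2/h(a)<1$. Take
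$V\in C_c^\infty(\R^k)$ with $\one_{U_0}\le V\le1$, whose support has diameter less
than $D$. Test (\ref{eq:h}), rescaled by $D$, on the product of a function $u(y)$
and a narrow bump function of $z$. This gives
\[
\theta\int Vu^2\le\kappa\cdot\frac12\int\nabla u\cdot a\nabla u
\qquad\text{for all }u\in C_c^\infty(\R^k).
\]
Equivalently, if ${\sf G}$ is the Green operator of ${\cal L}$ on $\R^k$, then
${\sf A}=\theta V^{1/2}{\sf G}V^{1/2}$ has norm at most $\kappa$ on $L^2$. Put
\[
v=\sum_{j\ge0}{\sf A}^jV^{1/2},\qquad w=1+\theta\,{\sf G}(V^{1/2}v)\ge1 .
\]
Then $V^{1/2}w=v$, so ${\cal L}w=-\theta Vw$, and $w$ is smooth by elliptic
regularity. Therefore
\[
H_a(\log w)={\cal L}w/w=-\theta V .
\]
Since $w-1$ is the potential of a compactly supported function, the derivatives of
$\log w$ of order $j=0,1,2$ are $O(|y|^{2-k-j})$ at infinity. So for large $K$, the
function $g_1=\chi(y/K)\log w$ satisfies
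\[
H_ag_1\le-\theta V+O(K^{-k})\one_{\{|y|\le K/2\}} .
\]
Now apply (\ref{eq:cyl}).

(b) Call a function on $\R^2$ radial if it is so after the linear change of
variables that turns ${\cal L}$ into $\frac12\Delta$. Take a radial
$p\in C_c^\infty(\R^2)$ with $p\ge\one_{U_0}$. Let $p_K(y)=(cK)^{-2}p(y/cK)$, with
$c$ so small that $p_K$ is supported in $\{|y|\le K/2\}$. The function $p_K-p$ is
radial and has integral zero. So for large $K$, the equation ${\cal L}g_0=p_K-p$
has a smooth radial solution supported in $\{|y|\le K/2\}$. Take $g_1=\theta g_0$,
with $\theta$ so small that $\theta\,\nabla g_0\cdot a\nabla g_0\le K^{-2}$, and
apply (\ref{eq:cyl}).
\end{proof}

\subsection{Martingale estimates}

Fix $g\in{\cal G}$. For $Q\in\dn$ with lowest corner $z_Q$, let
$g_Q(x)=g(2^n(x-z_Q))$, and define
\[
M^Q_t=\int_0^t\nabla g_Q(X_s)\cdot dM_s,\qquad
Z^Q_t=M^Q_t-\tfrac12\langle M^Q\rangle_t .
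\]
For $\beta>1$, let $q_n(\beta)=4^{-n}\,\#\{Q\in\dn:Z_1^Q>\beta\log n\}$.

\begin{lem}\label{lem:mart}
With probability one, for every $g\in{\cal G}$:
\begin{enumerate}
\item[(a)] $\max_{Q\in\dn}Z_1^Q\le2n$ for all large $n$;
\item[(b)] $\sup_n4^{-n}\sum_{Q\in\dn}(Z_1^Q)_+^2<\infty$;
\item[(c)] $\sum_nq_n(3)^{1/2}<\infty$, and $\sum_nq_n(\beta)\log n<\infty$ for
every $\beta>1$.
\end{enumerate}
\end{lem}

\begin{proof}
Each point lies in the supports of boundedly many $g_Q$, $Q\in\dn$. Hence
\begin{equation}\label{eq:brackets}
\sum_{Q\in\dn}\langle M^Q\rangle_1\le C4^n ,
\end{equation}
with a deterministic constant. The process $\exp(Z^Q_t)$ is a positive
supermartingale. Apply the maximal inequality to it from the first time $Z^Q$
reaches $1$, and then apply Doob's inequality to $M^Q$. For $\lambda\ge1$ this
gives
\[
\P[\sup_tZ_t^Q\ge\lambda]\le e^{1-\lambda}\,\P[\sup_tM_t^Q\ge1]
\le e^{1-\lambda}\,\E\langle M^Q\rangle_1 .
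\]
By (\ref{eq:brackets}),
\begin{equation}\label{eq:tail}
\sum_{Q\in\dn}\P[\sup_tZ_t^Q\ge\lambda]\le C4^ne^{-\lambda}.
\end{equation}
Part (a) follows by Borel--Cantelli. Also $\E q_n(\beta)\le Cn^{-\beta}$, so the
series in (c) have finite expectations. By monotonicity it is enough to consider
rational $\beta$.

For (b), It\^o's formula gives
\[
\sum_{Q\in\dn}(Z_1^Q)_+^2\le\sum_{Q\in\dn}\langle M^Q\rangle_1
+2\int_0^1\Big(\sum_{Q\in\dn}(Z_t^Q)_+\nabla g_Q(X_t)\Big)\cdot dM_t .
\]
The integrand is at most $C2^nZ^*$ in norm, where $Z^*=\max_Q\sup_tZ_t^Q$. By
(\ref{eq:tail}), $\E(Z^*)^2\le Cn^2$. So the stochastic integral exceeds $4^n$ with
probability at most $Cn^24^{-n}$. Borel--Cantelli and (\ref{eq:brackets}) complete
the proof.
\end{proof}

\subsection{A recursion across scales}

Fix a sample path for which Lemma~\ref{lem:mart} holds, and for which It\^o's
formula holds for all of the countably many functions $g_Q$. The rest of the
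argument is deterministic. In particular, the test function may now be chosen
depending on the whole path.

Let $Q_n(x)$ be the cube of $\dn$ containing $x$, and let $z_n(x)$ be its lowest
corner. Write $Z_n^g(x)$ for $(Z_1^Q)_+$ with $Q=Q_n(x)$, and put
\[
m_n(x)=4^n\mu\big(B(x,d\,2^{-n})\big)\ge4^n\mu(Q_n(x)).
\]
Call $x$ {\bf regular} if
\[
\int_{B(x,r)}|\alpha(y)-\alpha(x)|\,d\mu(y)=o\big(\mu(B(x,r))\big)
\qquad\text{as }r\downarrow0 .
\]
By the Lebesgue--Besicovitch differentiation theorem \cite[Chapter~2]{Mat},
$\mu$-a.e.\ point is regular.

\begin{lem}\label{lem:rec}
Let $x$ be regular, and let $K=2^p\ge d$. Suppose that (\ref{eq:test}) holds with
$a=\alpha(x)$. Then for all large $n$,
\begin{equation}\label{eq:rec}
4^n\mu\big(z_n(x)+2^{-n}U\big)\le
\theta^{-1}\big(Z_n^g(x)+2\|g\|_\infty\big)+2CK^{2-k}\,m_{n-p}(x).
\end{equation}
\end{lem}

\begin{proof}
Let $Q=Q_n(x)$ and $z=z_n(x)$. By It\^o's formula and the definition of $\alpha$,
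\[
Z_1^Q=g_Q(X_1)-g_Q(X_0)-\int_0^1\nabla g_Q(X_t)\cdot b_t\,dt
-4^n\int(H_{\alpha(y)}g)\big(2^n(y-z)\big)\,d\mu(y).
\]
The set $z+2^{-n}B_K$ contains the support of $g_Q$. It lies in the ball
$B=B(x,dK2^{-n})$, and $4^n\mu(B)=K^2m_{n-p}(x)$.

The drift term is at most $2^n\|\nabla g\|_\infty\mu(B)$ in absolute value, which
is $o(4^n\mu(B))$. Since $x$ is regular, replacing $\alpha(y)$ by $\alpha(x)$ in
the last term also makes an error $o(4^n\mu(B))$. Now (\ref{eq:test}) gives
\[
Z_1^Q+2\|g\|_\infty\ge\theta\,4^n\mu(z+2^{-n}U)
-\big(\theta CK^{-k}+o(1)\big)4^n\mu(B).\qedhere
\]
\end{proof}

For $U=B_{2d}$, the left-hand side of (\ref{eq:rec}) is at least $m_n(x)$, so we
obtain a recursion for $m_n(x)$. The rank enters through the factor $K^{2-k}$.

\begin{proof}[Proof of Theorem~\ref{thm:occ}]
(i) Let $x$ be regular, with $\rank\alpha(x)\ge3$. Since $h(\alpha(x))>0$, we can
apply Lemma~\ref{lem:test}(a) with $U=B_{2d}$ and a small $\theta$. Take $K=2^p$ so
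large that $2C/K\le\frac12$. By Lemma~\ref{lem:rec}, there are $g\in{\cal G}$ and
integers $j>p$ such that
\begin{equation}\label{eq:contract}
m_n(x)\le j\big(1+Z_n^g(x)\big)+\tfrac12m_{n-p}(x)\qquad\text{for all }n\ge j .
\end{equation}
For each of the countably many triples $(g,p,j)$, let $G$ be the Borel set of
points satisfying (\ref{eq:contract}). Put $S_n=\int_Gm_n\,d\mu\le4^n$. Then
\[
4^n\sum_{Q\in\dn}\mu(G\cap Q)^2\le S_n .
\]
By Cauchy--Schwarz and Lemma~\ref{lem:mart}(b),
\[
\int_GZ_n^g\,d\mu=\sum_{Q\in\dn}(Z_1^Q)_+\,\mu(G\cap Q)\le C'\sqrt{S_n},
\]
where $C'$ does not depend on $n$. Integrating (\ref{eq:contract}) over $G$ yields
\[
S_n\le j+jC'\sqrt{S_n}+\tfrac12S_{n-p}
\le j+(jC')^2+\tfrac14S_n+\tfrac12S_{n-p}.
\]
So $S_n$ is bounded, which proves (i).

(ii) Fix one of these sets $G$, and take any $g\in{\cal G}$. By (i) and
Cauchy--Schwarz,
\[
\mu\{x\in G:Z_n^g(x)>3\log n\}\le C'q_n(3)^{1/2}.
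\]
This is summable by Lemma~\ref{lem:mart}(c). Apply Borel--Cantelli under $\mu$,
with the function $g$ that defines $G$, and iterate (\ref{eq:contract}). We find
that
\begin{equation}\label{eq:crude}
m_n(x)=O(\log n)\qquad\text{for $\mu$-a.e.\ $x$ with }\rank\alpha(x)\ge3 .
\end{equation}

We use this to improve the constant $3$ to $1$. Let $G_i'$ be the set where
$m_n\le i\log n$ for all $n\ge2$. A cube of $\dn$ that meets $G_i'$ has mass at
most $i4^{-n}\log n$. Hence, for every $g\in{\cal G}$ and $\beta>1$,
\[
\mu\{x\in G_i':Z_n^g(x)>\beta\log n\}\le i\,q_n(\beta)\log n ,
\]
which is again summable. Thus for $\mu$-a.e.\ $x$ with $\rank\alpha(x)\ge3$,
\begin{equation}\label{eq:Zsharp}
\limsup_n\frac{Z_n^g(x)}{\log n}\le1\qquad\text{for all }g\in{\cal G}.
\end{equation}

Fix a regular point $x$ of rank at least $3$ at which (\ref{eq:crude}) and
(\ref{eq:Zsharp}) hold. Let $U$ be any bounded Borel set, and let $\theta>0$
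satisfy $\theta(\diam U)^2<h(\alpha(x))$. For all large $K=2^p$,
Lemmas~\ref{lem:test}(a) and~\ref{lem:rec} give
\[
\limsup_n\frac{4^n\mu(z_n(x)+2^{-n}U)}{\log n}
\le\frac1\theta+\frac{2C}K\limsup_n\frac{m_n(x)}{\log n}.
\]
Here $C$ does not depend on $K$. Letting $K\to\infty$ and then optimizing in
$\theta$, we obtain
\begin{equation}\label{eq:shape}
\limsup_n\frac{4^n\mu(z_n(x)+2^{-n}U)}{\log n}\le\frac{(\diam U)^2}{h(\alpha(x))}.
\end{equation}

Finally, fix $\delta>0$, and let $F\ni x$ satisfy $2^{-n-1}<\diam F\le2^{-n}$. The
set $2^n(F-z_n(x))$ lies in $B_{2d}$. Let $U$ be the union of the cubes of a fixed
grid of mesh $\delta$ that meet this set. Then
\[
\diam U\le(1+4\sqrt d\,\delta)\,2^n\diam F .
\]
Only finitely many sets $U$ arise in this way, and
$\log\log(1/\diam F)\sim\log n$. So (\ref{eq:shape}) bounds the upper limit in (ii)
by $(1+4\sqrt d\,\delta)^2/h(\alpha(x))$. Let $\delta\downarrow0$.

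(iii) In view of (ii), it is enough to consider regular points $x$ with
$\rank\alpha(x)=2$. Apply Lemma~\ref{lem:test}(b) with $U=B_{2d}$, followed by
Lemmas~\ref{lem:rec} and~\ref{lem:mart}(a). For every large $p$ we get
\[
m_n(x)\le C_p\,n+2C\,m_{n-p}(x)\qquad\text{for all large }n,
\]
where $C\ge1$ does not depend on $p$. Hence
$\limsup_nn^{-1}\log m_n(x)\le p^{-1}\log(2C)$. Letting $p\to\infty$ proves (iii).
\end{proof}

\section{Concluding remarks}

\begin{enumerate}
\item For Brownian motion, the whole occupation measure has nearly minimal energy
in every kernel \cite[Theorem~1.4]{PPS}. In general one must restrict it to a
subset, as in Theorem~\ref{thm:occ}(i). Indeed, let $X$ run first as a linear
Brownian motion and then as a spatial one. Its trace is capacity-equivalent to the
square, but its occupation measure has infinite energy in the kernel $1/r$.

\item The drift may be singular and adapted, but it cannot be an arbitrary
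continuous function. Antunovi\'c, Peres and Vermesi \cite{APV} give deterministic
H\"older drifts that raise the dimension of the Brownian trace above $2$.

\item In the plane $h\equiv0$, so Theorem~\ref{thm:area} says that the trace of
every planar continuous semimartingale is $\Hf$-null, and in particular has zero
area. We have not determined its exact gauge. When $k=2$ the recursion
(\ref{eq:rec}) does not contract, and it yields only the dimension. The gauge for
planar Brownian motion, found by Ray \cite{Ray} and Taylor \cite{Tay}, is
$r^2\log(1/r)\log\log\log(1/r)$.
\begin{quote}\it
For every planar continuous semimartingale, is the measure of $X(E)$ in this gauge
a universal multiple of $\int_E\sqrt{\det a_t}\,d\Gamma_t$?
\end{quote}
\end{enumerate}

\end{document}
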